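# The unitary representations of the unitary group of a von Neumann algebra

Claude

*Autonomous unpublished manuscript*

**Abstract.** Let $M$ be a von Neumann algebra with no finite type I summand, for example any infinite-dimensional factor. We classify the continuous unitary representations of $U(M)$, for both the norm topology and the strong operator topology, in terms of Hilbert modules over $M$. Every representation is, in a unique way, a direct sum of traceless tensor representations. For arbitrary $M$, every representation that is continuous for the strong topology embeds in a sum of tensor representations. We deduce that $U(\ell^2)$ has Kazhdan's property (T) in the norm topology, and that a $\mathrm{II}_1$ factor has property (T) if and only if its unitary group does. This answers questions of Bekka and Pestov.

## 1. Introduction

Let $M$ be a von Neumann algebra and $G=U(M)$. A *representation* of $G$ is a unitary representation $\pi$ on an arbitrary Hilbert space $H$ whose orbit maps $u\mapsto\pi(u)\xi$ are continuous for the norm topology of $G$. We call $\pi$ *normal* if the orbit maps are continuous for the strong operator topology of $G$. We call it *bounded* if $\pi:G\to B(H)$ is norm continuous.

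### Previous results

Jolissaint [J] proved that if $M$ is diffuse, then $G$ has no nontrivial finite-dimensional normal representation. We address the underlying problem of determining all representations. For unitary groups of operator algebras this problem goes back to Paterson [Pa]; see [BN1]. To my knowledge, the strongest earlier results are the following.

- For $M=B(\ell^2)$, Kirillov [K] and Olshanski [O] classified the normal representations; see also [N]. Pickrell [Pi] showed that all representations on separable spaces are normal.
- Solecki [S] treated the abelian case.
- For $\mathrm{II}_1$ factors, Enomoto and Izumi [EI] classified the indecomposable characters, and so the finite factor representations.
- Beltiţă and Neeb [BN1, BN2] and Nessonov [Ne] constructed and decomposed families of tensor representations.

Bekka [B] deduced from the Kirillov–Olshanski theorem that $U(\ell^2)$ has property (T) in the strong topology. The case of the norm topology was left open; see [Pe, §3.3]. Pestov [Pe, §§3.6–3.7] asked whether property (T) for $U(M)$ is related to the Connes–Jones property (T) of $M$.

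### Results

A *$(k,l)$-module* is a Hilbert space $\mathcal H$ with unital $*$-representations $L_1,\dots,L_k$ and unital $*$-antirepresentations $R_1,\dots,R_l$ of $M$, whose ranges commute with one another. We call these maps the *legs*. The module is *normal* if all its legs are normal. It carries the bounded representation
$$\Pi(u)=L_1(u)\cdots L_k(u)\,R_1(u^*)\cdots R_l(u^*).$$
Let $c^{ij}$ be the projection onto $\{\xi: L_i(x)\xi=R_j(x)\xi\text{ for all }x\in M\}$. It commutes with $\Pi(G)$. The *traceless part* of $\mathcal H$ is
$$\mathcal H^\circ=\bigcap_{i,j}\ker c^{ij}.$$

A *symmetric* $(k,l)$-module carries in addition a unitary representation of $\Sigma=S_k\times S_l$ that permutes the legs by conjugation in the natural way. For such a module, let
$$V(\mathcal H)=(\mathcal H^\circ)^\Sigma$$
be the space of $\Sigma$-fixed traceless vectors, with $G$ acting by $\Pi$. The case $k=l=0$ gives the trivial representations.

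Call $M$ *divisible* if it has no nonzero direct summand of finite type I.

**Theorem A.** *Let $M$ be divisible.*

1. *Every representation of $U(M)$ is equivalent to $\bigoplus_{k,l\ge0}V(\mathcal H_{k,l})$, for some symmetric $(k,l)$-modules $\mathcal H_{k,l}$. In particular, it is a direct sum of bounded representations.*
2. *If $\mathcal H,\mathcal H'$ are symmetric modules of different types $(k,l)$, then $V(\mathcal H)$ and $V(\mathcal H')$ are disjoint. If they have the same type, restriction is a bijection from the bounded maps of symmetric modules $\mathcal H\to\mathcal H'$ onto $\operatorname{Hom}_G(V(\mathcal H),V(\mathcal H'))$.*
3. *$V(\mathcal H)$ is normal if and only if $\mathcal H$ is normal.*

Thus the $\mathcal H_{k,l}$ are unique, and the irreducible representations of $U(M)$ correspond bijectively to the irreducible symmetric modules. No separability or amenability is assumed.

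For $M=B(\ell^2)$, the normal symmetric modules are $(\ell^2)^{\otimes k}\otimes(\overline{\ell^2})^{\otimes l}\otimes Y$, with $Y$ a representation of $\Sigma$. So the normal case of Theorem A for $B(\ell^2)$ is the Kirillov–Olshanski theorem.

**Theorem B.** *Let $M$ be any von Neumann algebra. Every normal representation of $U(M)$ is contained in a direct sum of representations $\Pi$ on normal modules. Equivalently, the strongly continuous positive definite functions on $U(M)$ are exactly the functions*
$$u\longmapsto\sum_{k,l\ge 0}\langle\Pi(u)\xi_{k,l},\xi_{k,l}\rangle ,$$
*where $\xi_{k,l}$ lies in a normal $(k,l)$-module and $\sum\|\xi_{k,l}\|^2<\infty$.*

**Theorem C.**

1. *If $M$ is properly infinite, then $U(M)$ has property (T) in the norm topology. This applies in particular to $U(\ell^2)$.*
2. *For a $\mathrm{II}_1$ factor $M$, the following are equivalent: $M$ has property (T); $U(M)$ has property (T) in the norm topology; $U(M)$ has property (T) in the strong topology.*

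We first classify bounded representations by a highest weight argument (§§3–4). The main step is §5, which shows that every representation is a direct sum of bounded ones. It uses vectors fixed by corner subgroups, as in Olshanski's work. It also uses an increasing sequence of matrix algebras adapted to the representation, in the spirit of Popa's iterative constructions [Po1].

## 2. Preliminaries and a character estimate

### Projections

We use the comparison theory of projections [T, Ch. V] freely. A *matrix subalgebra* of size $n$ is a copy $F$ of $M_n(\mathbb C)$ containing the unit of $M$. A *half* is a projection $p$ with $p\sim1-p$.

Let $M$ be divisible. Then $M$ has matrix subalgebras of all sizes. For each of them, $M\cong F\otimes(F'\cap M)$ and $F'\cap M$ is divisible. All halves are unitarily conjugate. We also need the following fact.

**(P)** For every projection $f$ and every $n$, there are equivalent projections $g_1,\dots,g_n$ that commute with $f$ and have sum $1$.

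In type $\mathrm{II}_1$, divide each of $f$ and $1-f$ into $n$ equivalent parts. In the properly infinite case, after cutting by a central projection and possibly exchanging $f$ and $1-f$, we may assume $f\precsim1-f$. Then $1-f\sim1$. Divide $1-f$ into $n$ projections equivalent to $1$, and add $f$ to the first.

### Generators

For $x=x^*\in M$, define the self-adjoint operator $\rho(x)$ by $\pi(e^{itx})=e^{it\rho(x)}$. If $f$ is a projection, then $\rho(f)$ has integer spectrum. If $\pi$ is bounded, it is a homomorphism of Banach–Lie groups, so $\rho$ extends to a bounded complex-linear Lie $*$-homomorphism $M\to B(H)$.

For any $\pi$, consider the invariant subspaces
$$H^{(d)}=\bigcap_{f\text{ a projection}}1_{[-d,d]}(\rho(f))H .$$
A positive contraction with finite spectrum is a convex combination of commuting projections. Hence $\|\pi(e^{ix})-1\|\le2d\|x\|$ on $H^{(d)}$, first for $x=x^*$ with finite spectrum and then for all $x=x^*$. So $\pi$ is bounded on $H^{(d)}$, and
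$$H^b=\overline{\textstyle\bigcup_dH^{(d)}}$$
is a direct sum of bounded representations.

### Subalgebras

For a von Neumann subalgebra $A$ with unit $1_A$, embed $U(A)$ in $G$ by $u\mapsto u+1-1_A$. Let $E_A$ be the projection onto the $U(A)$-fixed vectors, and put $E_f=E_{fMf}$ for a projection $f$. By the Alaoglu–Birkhoff theorem, $E_A$ lies in the weakly closed convex hull of $\pi(U(A))$.

Let $D\subset M$ be a finite-dimensional $*$-subalgebra. The irreducible representations of $U(D)$ are labelled by highest weights $\lambda$, which are integer vectors. Write $|\lambda|$ for the $\ell^1$-norm. All weights lie in the convex hull of the Weyl orbit of $\lambda$, so
$$|\lambda|=\max\{\|\rho_\lambda(x)\|:x=x^*\in D,\ \|x\|\le1\}.$$
Let $N_D$ act as $|\lambda|$ on the $\lambda$-isotypic subspace of $H$, and put
$$Z_D^d=1_{[0,d]}(N_D).$$
By the formula for $|\lambda|$, the projection $Z_D^d$ decreases as $D$ increases. Also $Z^0_D=E_D$.

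**Lemma 2.1.** *For $0<t\le1$ there is a probability measure $\nu_{D,t}$ on $\{u\in U(D):\|u-1\|\le2t\}$ such that, in every representation, $\pi(\nu_{D,t})$ is self-adjoint and*
$$\pm\pi(\nu_{D,t})\le\tfrac12\big(1+Z_D^{20/t^2}\big).$$

*Proof.* Independently in each block $M_n(\mathbb C)$ of $D$, take a Haar-random conjugate of
$$e^{i\theta}\operatorname{diag}\big(e^{it(n+1-2a)/n}\big)_{a=1}^n,$$
with $\theta$ uniform in $[-t,t]$. The resulting measure acts by a scalar on each irreducible representation.

Put $S(x)=(\sin x)/x$. By Weyl's character formula, a block with highest weight $\lambda_1\ge\dots\ge\lambda_n$ and $\sigma=\sum\lambda_a$ contributes the real factor
$$S(t\sigma)\prod_{a<b}\frac{S(x_{ab})}{S(y_{ab})},\qquad y_{ab}=\frac{t(b-a)}n,\quad x_{ab}=y_{ab}+\frac{t(\lambda_a-\lambda_b)}n .$$
Every factor has the form $S(x)/S(y)$ with $0\le y\le1$ and $x\ge y$. If $x\ge\pi$, its modulus is at most $1/(\pi\sin1)<1/2$. If $x<\pi$, its modulus is at most $e^{-(x^2-y^2)/6}$, because $\log S(x)+x^2/6$ decreases on $[0,\pi)$. So if the total product has modulus at least $1/2$, the sum of $x^2-y^2$ over all factors is at most $6\log2<5$.

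In one block, let $\mu$ be a median of the $\lambda_a$. Then
$$\sum_{a<b}(b-a)(\lambda_a-\lambda_b)=\frac n2\sum_{r=1}^{n-1}r(n-r)(\lambda_r-\lambda_{r+1})\ge\frac{n^2}4\sum_a|\lambda_a-\mu|.$$
Since $x^2-y^2\ge2y(x-y)$, this block contributes to the sum at least
$$t^2\sigma^2+\frac{t^2}2\sum_a|\lambda_a-\mu|\ \ge\ \frac{t^2}4\Big(|\sigma|+2\sum_a|\lambda_a-\mu|\Big)\ \ge\ \frac{t^2}4\sum_a|\lambda_a| .$$
Adding over the blocks, the scalar has modulus less than $1/2$ whenever $|\lambda|>20/t^2$. ∎

**Corollary 2.2.** *For every unit vector $\xi$ in a representation there is $d$ such that $\|Z^d_D\xi\|^2\ge1/2$ for all finite-dimensional $D$.*

*Proof.* Choose $t$ so that $\operatorname{Re}\langle\pi(u)\xi,\xi\rangle\ge3/4$ whenever $\|u-1\|\le2t$, and apply Lemma 2.1. ∎

## 3. Tensor representations

In §§3–5, $M$ is divisible. Fix a half $p$, and put $q=1-p$ and $K=U(pMp)\times U(qMq)$.

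A *bimodule* is a $(1,1)$-module, not necessarily normal. For a unital von Neumann subalgebra $A\subset M$, let $c_A$ be the projection onto the $A$-central vectors, and put $c=c_M$. If $F$ is a matrix subalgebra of size $n$ with matrix units $e_{ab}$, then
$$c_F=\frac1n\sum_{a,b}L(e_{ab})R(e_{ba}).$$

**Lemma 3.1.** *For every vector $\xi$ in a bimodule and every matrix subalgebra $F_0$,*
$$\inf_{F\supset F_0}\|(c_F-c)\xi\|=0,$$
*where $F$ runs over matrix subalgebras.*

*Proof.* Choose $F\supset F_0$ with $\|c_F\xi\|^2$ within $\varepsilon^2$ of its infimum. Put $\eta=c_F\xi$ and $Q=F'\cap M$, and let $\delta(x)=x\eta-\eta x$.

If $F_1$ is a unital copy of $M_2(\mathbb C)$ in $Q$, then $c_{F_1}\eta=c_{FF_1}\xi$, so $\|\eta-c_{F_1}\eta\|\le\varepsilon$. Hence $\|\delta(x)\|\le2\varepsilon\|x\|$ for $x\in F_1$.

Write $Q=M_2(\mathbb C)\otimes Q_0$. For $u\in U(Q_0)$, each of $e_{12}\otimes u$ and $e_{21}\otimes u$ lies in such a copy. So $\|\delta(e_{ab}\otimes u)\|\le2\varepsilon$ for $a\neq b$. The Leibniz rule gives the bound $4\varepsilon$ for $a=b$. By the Russo–Dye theorem, $\|\delta(x)\|\le12\varepsilon\|x\|$ on $Q$.

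Since $c_Q\eta$ lies in the closed convex hull of $\{u\eta u^*:u\in U(Q)\}$, we get $\|\eta-c_Q\eta\|\le12\varepsilon$. Finally, $c_Q\eta=c\xi$. ∎

Now let $\mathcal H$ be a $(k,l)$-module and put $d=k+l$. For the representation $\Pi$ we have $\rho=\sum_iL_i-\sum_jR_j$, so $N_F\le d$. Write $c_F^{ij}$ for $c_F$ in the bimodule $(L_i,R_j)$. For $F$ of size $n$, we claim that
$$\Big\|\,d-N_F-2\sum_{i,j}c_F^{ij}\Big\|\le\frac{3d^2}n. \tag{3.1}$$

To see this, compute the Casimir operator $\Omega=\frac1n\sum_{a,b}\rho(e_{ab})\rho(e_{ba})$ in two ways. On the $\lambda$-isotypic subspace it equals $\frac1n\sum_a\lambda_a(\lambda_a+n+1-2a)$. Positive entries of $\lambda$ occur only in the first $d$ places and negative entries only in the last $d$ places. So this number differs from $|\lambda|$ by at most $2d^2/n$.

On the other hand, expand $\Omega$ in terms of the legs. Each leg paired with itself contributes $1$. Each pair $L_i,R_j$ contributes $-2c_F^{ij}$. Each ordered pair of distinct legs of the same kind contributes $1/n$ times a unitary, the flip. This proves (3.1).

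**Lemma 3.2.** *Let $d=k+l\ge1$.*

1. *For $\xi\in\mathcal H^\circ$ and any matrix subalgebra $F_0$, we have $\inf_{F\supset F_0}\|Z_F^{d-1}\xi\|=0$.*
2. *The representation $\mathcal H^\circ$ is generated by the subspace*
$$\ker(\rho(p)-k)=\prod_iL_i(p)\prod_jR_j(q)\,\mathcal H .$$

*Proof.* (1) The projections $c_F^{ij}$ decrease as $F$ increases. Applying Lemma 3.1 to the pairs $(i,j)$ in turn, we make all $\|c_F^{ij}\xi\|$ small. Then enlarge $F$ so that $n$ is large. Now use (3.1) and $\|Z_F^{d-1}\xi\|\le\|(d-N_F)\xi\|$.

(2) The subspace lies in $\mathcal H^\circ$ because $c^{ij}L_i(p)R_j(q)=0$. Let $\mathcal H_1$ be the subrepresentation it generates.

Let $F$ have even size $n\ge2d$, and let $\lambda$ be a highest weight of $U(F)$ in $\mathcal H$ with $|\lambda|=d$. Since $\sum\lambda_a=k-l$, the positive entries of $\lambda$ sum to $k$. So $\rho(f)=k$ on the highest weight vectors of weight $\lambda$, where $f=\sum_{a\le n/2}e_{aa}$. As $f$ is conjugate to $p$, it follows that $(1-Z_F^{d-1})\mathcal H\subset\mathcal H_1$. By (1), $\mathcal H^\circ\subset\mathcal H_1$. ∎

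## 4. Bounded representations

We repeatedly use the following uniqueness principle. A continuous complex polynomial map on a unital C\*-algebra that vanishes on the unitaries is zero. Indeed, by analytic continuation in $z$, it vanishes at $e^{i(a+zb)}$ for all self-adjoint $a,b$ and all $z\in\mathbb C$, and hence near $1$.

**Lemma 4.1.** *Let $H,H'$ be bounded representations with $\rho(p)\le k$. Suppose they are generated by their $k$-eigenspaces $T,T'$ of $\rho(p)$. Then restriction is a bijection $\operatorname{Hom}_G(H,H')\to\operatorname{Hom}_K(T,T')$, compatible with adjoints and composition.*

*Proof.* Passing to $H\oplus H'$, we may assume $H=H'$. Let $P_T$ be the projection onto $T$. For $x\in pMq$ we have $[\rho(p),\rho(x)]=\rho(x)$, so $\rho(x)P_T=0$ and $P_T\rho(x^*)=0$.

Order products of the operators $\rho(x)$ according to the decomposition
$$M=qMp\oplus(pMp+qMq)\oplus pMq,$$
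as in the Poincaré–Birkhoff–Witt theorem. This shows that $P_T\pi(G)''P_T$ is generated by $\pi(K)|_T$. The projection $P_T$ belongs to $\pi(G)''$ and has central support $1$. Hence restriction is a $*$-isomorphism from $\pi(G)'$ onto $(\pi(K)|_T)'$. ∎

Symmetric $(k,l)$-modules are the unital $*$-representations of the algebraic crossed product
$$\mathcal A=\big(M^{\odot k}\odot(M^{\rm op})^{\odot l}\big)\rtimes\Sigma .$$
Consider the projection
$$\mathbf e=\big(p^{\otimes k}\otimes q^{\otimes l}\big)\,\frac1{|\Sigma|}\sum_{\sigma\in\Sigma}\sigma .$$
The corner $\mathbf e\mathcal A\mathbf e$ is the algebra of $\Sigma$-fixed elements of $(pMp)^{\odot k}\odot((qMq)^{\rm op})^{\odot l}$. It is spanned by the tensors $x^{\otimes k}\otimes y^{\otimes l}$.

**Lemma 4.2.** *The functor $\mathcal H\mapsto\mathbf e\mathcal H$ is an equivalence between the unital $*$-representations of $\mathcal A$ and those of $\mathbf e\mathcal A\mathbf e$.*

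*Proof.* Take a matrix subalgebra $F$ of size $n\ge2(k+l)$ in which $p$ has rank $n/2$. Let $\mathcal A_F\subset\mathcal A$ be the corresponding finite-dimensional algebra. Its irreducible representations are $(\mathbb C^n)^{\otimes(k+l)}\otimes Y$, with $Y$ an irreducible representation of $\Sigma$. The projection $\mathbf e$ is nonzero in each of them, because $(\mathbb C^{n/2})^{\otimes(k+l)}$ contains the regular representation of $\Sigma$.

So there are partial isometries $v_0=\mathbf e,v_1,\dots,v_m\in\mathcal A_F$ with $v_r^*v_r\le\mathbf e$ and $\sum v_rv_r^*=1$. A representation $\theta$ of $\mathbf e\mathcal A\mathbf e$ is the corner of the representation $a\mapsto[\theta(v_r^*av_s)]_{r,s}$ of $\mathcal A$. An intertwiner $J$ between corners has the unique extension $\sum v_rJv_r^*$. ∎

**Proof of Theorem A(2).** By Lemma 3.2, $V(\mathcal H)$ is generated by $\mathbf e\mathcal H$, which is its $k$-eigenspace for $\rho(p)$. Hence on every nonzero subrepresentation of $V(\mathcal H)$ we have $\max\operatorname{sp}\rho(p)=k$ and $\rho(1)=k-l$. This proves disjointness.

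For $u\in U(pMp)$ and $v\in U(qMq)$, the element $u+v^*\in K$ acts on $\mathbf e\mathcal H$ as $u^{\otimes k}\otimes v^{\otimes l}$. By the uniqueness principle, $K$-intertwiners and $\mathbf e\mathcal A\mathbf e$-intertwiners coincide. Now apply Lemmas 4.1 and 4.2. ∎

**Proof of Theorem A(3).** Normal modules clearly give normal representations. Conversely, let $V(\mathcal H)$ be normal.

For projections $f$, the operator $\rho(f)$ has spectrum in $\{-l,\dots,k\}$. It is therefore a fixed finite linear combination of operators $\Pi(e^{itf})$. So $f_\alpha\downarrow0$ implies $\rho(f_\alpha)\to0$ strongly on $V(\mathcal H)$.

Let $\xi\in\mathbf e\mathcal H$. For $f\le p$ we have $\langle\rho(f)\xi,\xi\rangle=\sum_i\langle L_i(f)\xi,\xi\rangle$. So each positive functional $\langle L_i(\cdot)\xi,\xi\rangle$, which is supported on $p$, is normal. The same argument with $f\le q$ applies to the $R_j$. The vectors on which all legs are normal form a closed $\mathcal A$-invariant subspace. It contains $\mathbf e\mathcal H$, so it equals $\mathcal H$. ∎

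**Proposition 4.3.** *Theorem A(1) holds for direct sums of bounded representations.*

*Proof.* By Zorn's lemma, it suffices to find a nonzero $V(\mathcal H)$ inside a given nonzero bounded representation. We may assume that $\rho(1)$ is a scalar $m$.

Let $k$ be the largest eigenvalue of any $\rho(f)$, with $f$ a projection. Put $l=k-m$ and $d=k+l$. Then $k,l\ge0$, and $-l\le\rho(f)\le k$ for all projections $f$. If $d=0$ the representation is trivial, so assume $d\geq 1$.

*Step 1: the space $T=\ker(\rho(p)-k)$ is nonzero.* Choose $f$ such that $\rho(f)$ has eigenvalue $k$, and take $g_1,\dots,g_{2d}$ as in (P). Choose a joint eigenvector of all $\rho(fg_r)$ and $\rho((1-f)g_r)$ on which $\rho(f)=k$. Its positive eigenvalues sum to at most $k$, and its negative ones to at least $-l$. So at most $d$ of them are nonzero. Hence there is a sum $g$ of $d$ of the $g_r$ such that
$$W=\ker(\rho(fg)-k)\cap\ker\rho(1-g)\ne0 .$$

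For a projection $h\le1-g$, the operator $\rho(h)$ preserves $W$. By maximality of $k$, both $\rho(h)\le0$ and $\rho(1-g-h)\le0$ on $W$. Thus $\rho(h)=0$ on $W$.

Choose $v$ with $v^*v=g$ and $vv^*=1-g$, and take $h=v(g-fg)v^*$. Then $fg+h$ is a half and $\rho(fg+h)=k$ on $W$. Since halves are conjugate, $T\neq0$.

*Step 2: the action of $K$ on $T$ is polynomial.* By maximality of $k$, on $T$ we have $\rho(f)\ge0$ for $f\le p$ and $\rho(f)\le0$ for $f\le q$. For $x\in pMp$ put
$$P(x)=\frac1{k!}\sum_{\sigma\in S_k}\operatorname{sgn}(\sigma)\prod_{\gamma\text{ a cycle of }\sigma}\rho\big(x^{|\gamma|}\big)\big|_T .$$
This is a homogeneous polynomial of degree $k$.

Suppose $u=\sum z_af_a\in U(pMp)$ has finite spectrum. On a joint eigenspace in $T$, the $\rho(f_a)$ are nonnegative integers $m_a$ with sum $k$. There the operators $\rho(u^r)=\sum m_az_a^r$ are the power sums of $k$ numbers. By Newton's formula for the $k$-th elementary symmetric function, $P(u)=\prod z_a^{m_a}$ on this eigenspace. So $P(u)=\pi(u+q)|_T$, and by continuity this holds for all $u\in U(pMp)$.

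In the same way, using $l$ and $-\rho$, we get a homogeneous polynomial $P'$ of degree $l$ on $qMq$ with $P'(v)=\pi(p+v^*)|_T$ for unitary $v$. By the uniqueness principle, $P$ is multiplicative, $P'$ is antimultiplicative, both preserve adjoints, and their ranges commute. Polarization gives a unital $*$-representation of $\mathbf e\mathcal A\mathbf e$ on $T$ with
$$x^{\otimes k}\otimes y^{\otimes l}\longmapsto P(x)P'(y).$$

By Lemma 4.2 there is a symmetric module $\mathcal H$ with $\mathbf e\mathcal H\cong T$ as representations of $K$. By Lemma 4.1, $V(\mathcal H)$ is equivalent to the subrepresentation generated by $T$. ∎

**Corollary 4.4.** *Let $\pi$ be a direct sum of bounded representations, $C\subset H$ a compact set, $F_0$ a matrix subalgebra, and $\varepsilon>0$. There is a matrix subalgebra $F\supset F_0$ with $\|(E_F-E_M)\xi\|<\varepsilon$ for all $\xi\in C$. The estimate persists when $F$ is enlarged.*

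*Proof.* The projections $E_F-E_M$ decrease as $F$ increases, so finitely many vectors can be treated in turn. By approximation, it suffices to treat one vector in one $V(\mathcal H)$ with $d\ge1$. There $E_F\le Z_F^{d-1}$, and Lemma 3.2 applies. ∎

## 5. Every representation is a sum of bounded ones

Let $\pi$ be an arbitrary representation. For a projection $f$, let $B_f$ be the projection onto the space $H^b$ for the restriction of $\pi$ to $U(fMf)$. It commutes with $\pi(U(fMf))$, and $E_f\le B_f$.

**Lemma 5.1.** *If $f,g$ are orthogonal equivalent projections, then $E_g\le B_f$.*

*Proof.* Write $(f+g)M(f+g)=M_2(Q)$, with $f=e_{11}$ and $g=e_{22}$. A diagonal unitary $\operatorname{diag}(u,v)$ preserves $E_gH$ and acts there as $\operatorname{diag}(u,u)$. The latter commutes with $SU(2)\subset M_2(\mathbb C)$.

Let $Y_j$ be the projection onto the sum of the $SU(2)$-isotypic subspaces whose types have dimension at most $j$. Put $\varepsilon=1/12$, and let $W_j\subset E_gH$ be the spectral subspace of $E_gY_jE_g$ for $[1-\varepsilon^2,1]$. Then $W_j$ is invariant under all diagonal unitaries. Since $Y_j\uparrow1$, the $W_j$ span a dense subspace of $E_gH$. It remains to show that $W_j\subset B_fH$.

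For $\eta\in W_j$ we have $\|(1-Y_j)\eta\|\le\varepsilon\|\eta\|$. Hence there is a neighbourhood $O$ of $1$ in $SU(2)$ such that
$$\|(\pi(a)-1)|_{W_j}\|\le3\varepsilon=\tfrac14\qquad(a\in O). \tag{5.1}$$
The same bound holds for conjugates of $a$ by diagonal unitaries of $M_2(Q)$.

Let $X$ span the Lie algebra of the diagonal circle $\mathbb T\subset SU(2)$. Its adjoint orbit is a sphere. So we can choose $h_0=h_4=1$ and $h_1,h_2,h_3\in SU(2)$ near $1$ such that the points $\operatorname{Ad}(h_i)X$, $0\le i\le3$, are affinely independent and $a_i=h_{i-1}^{-1}h_i\in O$. The map
$$\Psi:\mathbb T^4\to SU(2),\qquad\Psi(t_1,\dots,t_4)=\prod_{i=1}^4t_ia_it_i^{-1},$$
sends $1$ to $1$. Its partial derivatives there are $\operatorname{Ad}(h_{i-1})X-\operatorname{Ad}(h_i)X$, and these span $\mathfrak{su}(2)$. So for some $\delta>0$ the image of $\Psi$ contains $\operatorname{diag}(e^{is},e^{-is})$ for all $|s|\le\delta$.

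Let $b\in Q$ be any projection. Conjugating $a_i$ by $t_i\otimes b+1\otimes(1-b)$, we write $\operatorname{diag}(e^{isb},e^{-isb})$ as a product of four elements satisfying (5.1). Therefore
$$\big\|\big(e^{is\rho(e_{11}\otimes b)}-1\big)\big|_{W_j}\big\|\le1\qquad(|s|\le\delta).$$
So $\rho(e_{11}\otimes b)$ has norm at most $\pi/\delta$ on $W_j$, uniformly in $b$. ∎

**Lemma 5.2.** *For every $\zeta\ne0$ there is $n$ such that, among any $n$ orthogonal projections $f_1,\dots,f_n$, at least one satisfies $E_{f_i}\zeta\ne0$.*

*Proof.* Let $\|\zeta\|=1$. Choose $m$ such that $\operatorname{Re}\langle\pi(v)\zeta,\zeta\rangle\ge1/2$ on $O=\{v\in G:\|v-1\|\le\pi/m\}$. Every $u\in U(f_iMf_i)$ equals $v^m$ for some $v\in O\cap U(f_iMf_i)$, and
$$0\le\frac{1+\operatorname{Re}\pi(v)}2\le1-\frac{1-\operatorname{Re}\pi(u)}{2m^2}.$$
Take convex combinations of the $\pi(u)$ converging weakly to $E_{f_i}$, and pass to a weak cluster point of the middle terms. This gives an operator $A_i$ in the weakly closed convex hull of $\pi(O\cap U(f_iMf_i))$ with
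$$0\le A_i\le1-\frac{1-E_{f_i}}{2m^2}.$$

All the $A_i$ and $E_{f_j}$ commute. Since the $f_i$ are orthogonal, $A_1\cdots A_n$ lies in the weakly closed convex hull of $\pi(O)$. If $E_{f_i}\zeta=0$ for all $i$, then
$$\tfrac12\le\langle A_1\cdots A_n\zeta,\zeta\rangle\le\big(1-\tfrac1{2m^2}\big)^n,$$
which fails for large $n$. ∎

Now write $M=M_2(Q)$ with $p=e_{11}$ and $q=e_{22}$, and put $s=e_{12}+e_{21}$. The next lemma shows that, for a vector fixed by $U(qMq)$, a spectral bound for the single generator $\rho(s)$ controls all generators.

**Lemma 5.3.** *For every $d$, the space $W=E_qH\cap1_{[-d,d]}(\rho(s))H$ is contained in $H^{(5d)}$.*

*Proof.* The space $W$ is $K$-invariant, because $\operatorname{diag}(u,v)$ acts on $E_qH$ as $\operatorname{diag}(u,u)$, which commutes with $s$.

Let $A\cong\mathbb C^m$ be a unital $*$-subalgebra of $Q$. We first show that $W\subset Z^d_{M_2(A)}H$. The diagonal torus of $U(M_2(A))=U(2)^m$ lies in $K$. So $W$ is spanned by weight vectors, with weights of the form $((w_a,0))_{a\le m}$.

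Consider a nonzero isotypic component of such a vector. It has the same weight, and it lies in $1_{[-d,d]}(\rho(s))H$. Since the weight $(w_a,0)$ occurs, the highest weight of the $a$-th factor is $(\alpha_a,-\beta_a)$ with $\alpha_a,\beta_a\ge0$. Weight spaces of irreducible representations of $U(2)$ are one-dimensional. So the component is a tensor product of weight vectors with a vector in the multiplicity space.

In the model of homogeneous polynomials in $X,Y$, the weight vectors are the monomials, which are mutually orthogonal. The eigenvector of $s$ with the top eigenvalue $\alpha_a+\beta_a$ is $(X+Y)^{\alpha_a+\beta_a}$, and it is orthogonal to no monomial. Hence $\sum_a(\alpha_a+\beta_a)\le d$, as claimed.

Call a projection *good* if it is $K$-conjugate to an element of some $M_2(A)$ as above. We have shown that $W\subset1_{[-d,d]}(\rho(f))H$ for good $f$. The spectral projections of $\rho(f)$ are the Fourier coefficients of $t\mapsto\pi(e^{itf})$, so they depend strongly continuously on $f$ in norm. It therefore suffices to show that every projection $f$ is a norm limit of orthogonal sums of five good projections.

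By the standard description of two projections,
$$f=f\wedge p+f\wedge q+\begin{pmatrix}a&\sqrt{a-a^2}\,v\\ v^*\sqrt{a-a^2}&v^*(1-a)v\end{pmatrix},$$
where $v\in Q$ is a partial isometry and $0\le a\le vv^*$. The first two summands are good. After a norm approximation, we may assume that $a=\sum_it_ib_i$, where the $b_i$ are finitely many projections with sum $vv^*$.

Split each $b_i$ into its finite and properly infinite parts, and halve the latter. Adding over $i$ gives $vv^*=b^{(0)}+b^{(1)}+b^{(2)}$. These projections commute with $a$, the projection $b^{(0)}$ is finite, and $b^{(1)}\sim b^{(2)}\sim b^{(1)}+b^{(2)}$.

Each partial isometry $b^{(r)}v$ extends to a unitary $u_r\in Q$. For $r=0$ this holds because equivalent finite projections have equivalent complements. For $r=1,2$ it holds because the complements of the initial and final projections are both equivalent to $1$. The third summand of $f$ is now
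$$\sum_{r=0}^2\begin{pmatrix}1&0\\0&u_r^*\end{pmatrix}\begin{pmatrix}ab^{(r)}&\sqrt{a-a^2}\,b^{(r)}\\ \sqrt{a-a^2}\,b^{(r)}&(1-a)b^{(r)}\end{pmatrix}\begin{pmatrix}1&0\\0&u_r\end{pmatrix},$$
an orthogonal sum of three good projections. ∎

**Proof of Theorem A(1).** By Proposition 4.3, we must show that $H=H^b$. Passing to the orthogonal complement of $H^b$, it suffices to show that $H\ne0$ implies $H^b\ne0$. Fix a unit vector $\xi$.

*Step 1: a sequence of matrix algebras adapted to $\pi$.* We construct matrix subalgebras $F_1\subsetneq F_2\subsetneq\cdots$, starting with the copy $F_1$ of $M_2(\mathbb C)$ that contains $p$ and $s$. For each $m$ we fix a partition $\mathcal P_m$ of $q$ into minimal projections of $F_m$. We require that
$$\|(E_{fF_{m+1}f}-E_f)B_f\zeta\|<\frac1m\qquad\big(f\in\mathcal P_1\cup\dots\cup\mathcal P_m,\ \ \zeta\in\pi(U(F_m))\xi\big).$$

This can be arranged as follows. If $f\in\mathcal P_r$, then $fMf$ is divisible. Moreover, $F\mapsto fFf$ is an order isomorphism from the matrix subalgebras of $M$ containing $F_r$ onto the matrix subalgebras of $fMf$. So we can apply Corollary 4.4 to $U(fMf)$ acting on $B_fH$, for each of the finitely many $f$ in turn.

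Let $H_\infty$ be the closed span of $\bigcup_m\pi(U(F_m))\xi$. Then
$$\lim_mE_{fF_mf}B_f\zeta=E_f\zeta\qquad\Big(\zeta\in H_\infty,\ f\in\bigcup_r\mathcal P_r\Big). \tag{5.2}$$

*Step 2: a vector of extremal weight.* Take $d$ from Corollary 2.2. The projections $Z^d_{F_m}$ decrease and preserve $H_\infty$. So
$$H_0=H_\infty\cap\bigcap_mZ^d_{F_m}H$$
is nonzero. It is invariant under every $U(F_m)$. Let $d_0\le d$ be the largest eigenvalue of any $N_{F_m}$ on $H_0$. It is attained for all large $m$.

Fix such an $m$ with $F_m$ of size at least $2d_0$. Permuting a highest weight, we find a nonzero weight vector $\eta\in H_0$ whose weight has $\ell^1$-norm $d_0$ and is supported on coordinates under $p$. So there is a self-adjoint contraction $x\in pF_mp$ with $\rho(x)\eta=d_0\eta$.

Let $m'\ge m$, and let $y\in qF_{m'}q$ be a self-adjoint contraction. Then $\|x\pm y\|\le1$, so $\rho(x)\pm\rho(y)\le d_0$ on $H_0$. Since $\rho(x)$ and $\rho(y)$ commute, $\rho(y)\eta=0$. Thus $\eta$ is fixed by all the groups $U(qF_{m'}q)$. Also $\eta\in1_{[-d,d]}(\rho(s))H$, because $s\in F_1$.

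*Step 3: the vector $\eta$ is fixed by $U(qMq)$.* Fix $r$ with $|\mathcal P_r|\ge3$. For $f\in\mathcal P_r$, the vector $B_f\eta$ is fixed by $U(fF_mf)$ for all $m\ge r$. So (5.2) gives $B_f\eta=E_f\eta$. For distinct $f,g\in\mathcal P_r$, Lemma 5.1 now gives
$$E_g\eta=E_gB_f\eta=E_gE_f\eta .$$
The right side is symmetric in $f$ and $g$. Hence $\eta'=E_f\eta$ does not depend on $f\in\mathcal P_r$.

The vector $\eta'$ is fixed by $U(fMf)$ for every $f\in\mathcal P_r$. It is also fixed by $U((f+g)F_r(f+g))$ for distinct $f,g\in\mathcal P_r$. Indeed, this group fixes $\eta$ and commutes with $E_h$ for any third $h\in\mathcal P_r$.

By the Lie–Trotter formula, the self-adjoint $x$ with $\pi(e^{itx})\eta'=\eta'$ for all $t$ form a real vector space. This space contains the self-adjoint part of each $fMf$. It also contains $uw+w^*u^*$, for $u\in U(fMf)$ and $w\in F_r$ a partial isometry from $g$ to $f$. These elements span the self-adjoint part of $qMq$. So $\eta'$ is fixed by $U(qMq)$, and
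$$\eta'=E_q\eta'=E_qE_f\eta=E_q\eta .$$

It follows that $E_f(\eta-E_q\eta)=0$ for all $f\in\mathcal P_r$. Since $|\mathcal P_r|\to\infty$, Lemma 5.2 gives $\eta=E_q\eta$. By Lemma 5.3, $0\ne\eta\in H^{(5d)}$. ∎

As a consequence, Pickrell's theorem extends from $B(\ell^2)$ to all factors with separable predual.

**Corollary 5.4.** *If $M$ is an infinite-dimensional factor with separable predual, then every representation of $U(M)$ on a separable Hilbert space is normal.*

*Proof.* If $V(\mathcal H)$ is separable, so is $\mathcal H=\sum_rv_r\mathbf e\mathcal H$. Every $*$-representation of such a factor on a separable space is normal ([FF]; see also [T, §V.5]). Apply this to the legs of $\mathcal H$. ∎

## 6. Proof of Theorem B

Write $M=M_{\rm I}\oplus M_{\rm d}$, where $M_{\rm d}$ is divisible and $M_{\rm I}=\prod_nM_n(A_n)$ with each $A_n$ abelian. By Theorem A we may assume $M_{\rm I}\neq0$. Let $\pi\neq0$ be normal. By Zorn's lemma, it suffices to embed a nonzero subrepresentation.

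Consider the directed family of algebras $D=\prod_nM_n(D_n)$, with $D_n\subset A_n$ unital and finite-dimensional. The groups $U(D)$ are compact in the strong topology, and their union is norm dense in $U(M_{\rm I})$. An irreducible representation of $U(D)$ involves only finitely many blocks. So $Z_D^d$ is defined as before, and Corollary 2.2 extends to these $D$ by taking decreasing limits. For some $d$, the $G$-invariant subspace $\bigcap_DZ_D^dH$ is therefore nonzero. We may assume that it is $H$.

Using maximal C\*-tensor products, put
$$\mathcal C=\bigoplus_{k+l\le d}M_{\rm I}^{\otimes k}\otimes(M_{\rm I}^{\rm op})^{\otimes l},\qquad\hat u=\bigoplus_{k+l\le d} u^{\otimes k}\otimes(u^*)^{\otimes l}\in\mathcal C .$$

An irreducible representation of $U(D)$ with highest weight $\lambda$ embeds in a tensor product of $|\lambda|$ defining representations, or their conjugates, of the blocks on which it is nontrivial. Each block representation $D\to M_n(\mathbb C)$ extends to a $*$-homomorphism on $M_{\rm I}$, by extending a character of $D_n$ to $A_n$. Compressing these tensor products and summing over isotypic subspaces, we obtain a unital completely positive map $\Phi_D:\mathcal C\to\pi(U(D))''$ with
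$$\Phi_D(\hat u)=\pi(u)\quad(u\in U(D)),\qquad\Phi_D(\iota(z))\le1-E_{Dz}\le1-E_z .$$
Here $z$ is any central projection of $D$, and $\iota:M_{\rm I}\to\mathcal C$ is any one of the tensor legs.

Let $\Phi:\mathcal C\to\pi(U(M_{\rm I}))''$ be a pointwise weak cluster point of the $\Phi_D$. Let $\Phi=J^*\sigma(\cdot)J$ be its minimal Stinespring dilation, on a space $\mathcal K=\bigoplus\mathcal K_{k,l}$. Since $\Phi(\hat u)=\pi(u)$ is unitary, we have $\sigma(\hat u)J=J\pi(u)$ for all $u\in U(M_{\rm I})$.

If $z_\alpha\downarrow0$ are central projections of $M_{\rm I}$, then $E_{z_\alpha}\to1$ strongly, because $\pi$ is normal. So each functional $\langle\sigma(\iota(\cdot))J\xi,J\xi\rangle$ is normal on the centre of $M_{\rm I}$. It is then normal on $M_{\rm I}$, since $x\le\operatorname{Tr}(x)1$ for positive $x\in M_n(A_n)$. By minimality of the dilation, each $\mathcal K_{k,l}$ is a normal $(k,l)$-module over $M_{\rm I}$.

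By Arveson's commutant lifting theorem [A, Theorem 1.3.1], the formula $\tilde a\,\sigma(x)J\xi=\sigma(x)Ja\xi$ defines a normal $*$-homomorphism $a\mapsto\tilde a$ from $\Phi(\mathcal C)'$ to $\sigma(\mathcal C)'$. This lifts $\pi|_{U(M_{\rm d})}$ to a normal representation on each $\mathcal K_{k,l}$, commuting with the legs of $M_{\rm I}$.

By Theorem A, $\mathcal K_{k,l}=\bigoplus_{k',l'}V(\mathcal H_{k',l'})$ for normal symmetric modules $\mathcal H_{k',l'}$ over $M_{\rm d}$. By Theorem A(2), the legs of $M_{\rm I}$ extend to commuting normal legs on each $\mathcal H_{k',l'}$. So $\mathcal H_{k',l'}$ becomes a normal $(k+k',l+l')$-module over $M$, and $J$ embeds $\pi$ in the direct sum of these modules. ∎

## 7. Proof of Theorem C

A topological group has property (T) if there are a compact set $C$ and $\varepsilon>0$ such that
$$\sup_{u\in C}\|\pi(u)\xi-\xi\|\ge\varepsilon\|\xi\|$$
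for all $\xi$, in every continuous unitary representation without nonzero fixed vectors.

Consider the following condition on $M$.

**(G)** There are a finite set $X\subset M$ and $\kappa>0$ such that, in every bimodule, normal or not,
$$\sum_{x\in X}\|x\xi-\xi x\|^2\ge\kappa\|\xi-c\xi\|^2 .$$

**Lemma 7.1.** *Condition (G) holds if $M$ is properly infinite, or if $M$ is a $\mathrm{II}_1$ factor with property (T).*

*Proof.* If $M$ is properly infinite, take isometries $v_1,v_2$ with orthogonal ranges. For a unit vector $\xi$ we have $\|v_i\xi\|=1$ and $\|\xi v_1\|^2+\|\xi v_2\|^2\le1$. So $\|v_i\xi-\xi v_i\|\ge1-2^{-1/2}$ for some $i$.

For a $\mathrm{II}_1$ factor with property (T), the inequality for normal bimodules follows from [CJ, Proposition 1]. We may take $X=X^*\subset U(M)$. Every bimodule is the direct sum of a normal one, one with singular left leg, and one with singular right leg. We treat a singular left leg; the other case is symmetric.

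Let $\xi$ be a unit vector with $\|u\xi-\xi u\|\le\delta$ for all $u\in X$, where $\delta>0$. The singular state $\omega(x)=\langle x\xi,\xi\rangle$ satisfies $\|\omega\circ\operatorname{Ad}u-\omega\|\le2\delta$ for $u\in X$.

By Day's convexity argument, $\omega$ is a weak\* limit of normal states $\psi$ with $\|\psi\circ\operatorname{Ad}u-\psi\|\le3\delta$ for $u\in X$. In detail, choose normal states $\psi_i\to\omega$ and, by Goldstine's theorem, normal functionals $\theta_{i,u}\to\omega\circ\operatorname{Ad}u-\omega$ of norm at most $2\delta$. Then $\psi_i\circ\operatorname{Ad}u-\psi_i-\theta_{i,u}\to0$ weakly in $M_*$, and Mazur's theorem applies.

Write $\psi=\tau(h\,\cdot)$, where $\tau$ is the trace. The Powers–Størmer inequality gives $\|uh^{1/2}-h^{1/2}u\|_2^2\le3\delta$. The inequality for the normal bimodule $L^2(M)$ then gives
$$\|h^{1/2}-1\|_2^2\le2\big(1-\tau(h^{1/2})^2\big)\le6\delta|X|/\kappa .$$
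Since $\|\psi-\tau\|\le 2\|h^{1/2}-1\|_2$, we obtain $2=\|\omega-\tau\|\le2(6\delta|X|/\kappa)^{1/2}$. So $\delta\ge\kappa/(6|X|)$, and (G) holds with a smaller constant. ∎

**Lemma 7.2.** *Let $M$ be divisible and satisfy (G), and let $d_0\ge1$. There is a random matrix subalgebra $F$, taking finitely many values, such that*
$$\mathbb E\,Z_F^{d-1}\le\tfrac12\quad\text{on }\mathcal H^\circ$$
*for every $(k,l)$-module $\mathcal H$ with $1\le d=k+l\le d_0$.*

*Proof.* In $\mathcal B=M\otimes_{\max}M^{\rm op}$, consider $\Delta=\sum_{x\in X}|x\otimes1-1\otimes x|^2$. By (G), its spectrum lies in $\{0\}\cup[\kappa,\infty)$, and the projection $1_{\{0\}}(\Delta)\in\mathcal B$ acts as $c$ in every bimodule. So the $c_F-c$ are projections in $\mathcal B$.

By Lemma 3.1 and the GNS construction, $\inf_F\omega(c_F-c)=0$ for every positive functional $\omega$ on $\mathcal B$. By Hahn–Banach separation and the Jordan decomposition, $0$ lies in the norm-closed convex hull of the $c_F-c$.

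So we can choose a random $F$ with $\|\mathbb E\,c_F-c\|\le1/(8d_0^2)$. Enlarging its values only decreases $c_F$, so we may assume that all of them have size at least $12d_0^2$. By (3.1), on $\mathcal H^\circ$ we have
$$\mathbb E\,Z_F^{d-1}\le\mathbb E(d-N_F)\le\frac{2kl}{8d_0^2}+\frac14\le\frac12 .\qquad∎$$

**Proposition 7.3.** *If $M$ is divisible and satisfies (G), then $U(M)$ has property (T) in the norm topology.*

*Proof.* For $m\ge0$, let $F_m$ be the random subalgebra of Lemma 7.2 for $d_0=20\cdot4^{m+1}$. Let $\mu_0$ be the average of the Haar measures of $U(F_0)$. For $m\ge1$, let $\mu_m=\mathbb E\,\nu_{F_m,2^{-m}}$.

Let $\mathcal H$ be a $(k,l)$-module with $d=k+l\ge1$. If $d\le80$, then $\Pi(\mu_0)=\mathbb E\,E_{F_0}$ has norm at most $1/2$ on $\mathcal H^\circ$. Otherwise $20\cdot4^m<d\le20\cdot4^{m+1}$ for some $m\ge1$, and Lemmas 2.1 and 7.2 give
$$\pm\Pi(\mu_m)\le\tfrac12\big(1+\mathbb E\,Z_{F_m}^{d-1}\big)\le\tfrac34\quad\text{on }\mathcal H^\circ .$$

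The support $S_m$ of $\mu_m$ is norm compact, and for $m\ge1$ it lies within $2^{1-m}$ of $1$. So the infinite product $u_0u_1u_2\cdots$ converges in norm, uniformly on $\prod_mS_m$. Its range $C$ is norm compact and carries the image $\mu$ of $\bigotimes_m\mu_m$. In every representation, $\pi(\mu)$ is the strong limit of $\pi(\mu_0)\cdots\pi(\mu_m)$.

By Theorem A, a representation without nonzero fixed vectors is a direct sum of representations $V(\mathcal H_{k,l})$ with $k+l\ge1$. Hence $\|\pi(\mu)\|\le3/4$, and
$$\sup_{u\in C}\|\pi(u)\xi-\xi\|\ge\|\pi(\mu)\xi-\xi\|\ge\tfrac14\|\xi\| .\qquad∎$$

**End of the proof of Theorem C.** Lemma 7.1 and Proposition 7.3 prove (1). They also show that the unitary group of a $\mathrm{II}_1$ factor with property (T) has property (T) in the norm topology. The same pair $(C,\varepsilon)$ then works for the strong topology.

Finally, let $M$ be a $\mathrm{II}_1$ factor such that $U(M)$ has property (T) in the strong topology, with pair $(C,\varepsilon)$. In every normal representation,
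$$\|\xi-E_M\xi\|\le\varepsilon^{-1}\sup_{u\in C}\|\pi(u)\xi-\xi\| . \tag{7.1}$$
Let $\Phi:M\to M$ be completely positive, with $\Phi(1)\le1$ and $\tau\circ\Phi\le\tau$. The function $\varphi_\Phi(u)=\tau(\Phi(u)u^*)$ is a diagonal coefficient of $\Pi$ on the normal bimodule associated with $\Phi$. It is $2$-Lipschitz for $\|\cdot\|_2$.

First take $\Phi$ to be the trace-preserving conditional expectation onto the von Neumann algebra generated by $C$. Then $\varphi_\Phi=1$ on $C$, and so $\varphi_\Phi=1$ everywhere by (7.1). Thus $C$ generates $M$, and $M$ has separable predual.

Next, let $\Phi_n$ be such maps with $\|\Phi_n(x)-x\|_2\to0$ for all $x\in M$. Then $\varphi_{\Phi_n}\to1$ uniformly on $C\cup\{1\}$, and hence uniformly on $U(M)$ by (7.1). Since
$$\|\Phi_n(u)-u\|_2^2\le2-2\operatorname{Re}\varphi_{\Phi_n}(u),$$
the maps $\Phi_n$ converge to the identity uniformly in $\|\cdot\|_2$ on the unit ball. For a $\mathrm{II}_1$ factor with separable predual, this uniform convergence for every such sequence is equivalent to property (T); see [AP, Ch. 14] and [Po2, §4]. ∎

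## References

- [AP] C. Anantharaman, S. Popa, *An introduction to $\mathrm{II}_1$ factors*, book manuscript.
- [A] W. Arveson, Subalgebras of C\*-algebras, *Acta Math.* 123 (1969).
- [B] B. Bekka, Kazhdan's property (T) for the unitary group of a separable Hilbert space, *Geom. Funct. Anal.* 13 (2003).
- [BN1] D. Beltiţă, K.-H. Neeb, Schur–Weyl theory for C\*-algebras, arXiv:1101.6034.
- [BN2] D. Beltiţă, K.-H. Neeb, Polynomial representations of C\*-algebras and their applications, arXiv:1608.02445.
- [CJ] A. Connes, V. Jones, Property T for von Neumann algebras, *Bull. London Math. Soc.* 17 (1985).
- [EI] T. Enomoto, M. Izumi, Indecomposable characters of infinite dimensional groups associated with operator algebras, arXiv:1308.6329.
- [FF] J. Feldman, J. M. G. Fell, Separable representations of rings of operators, *Ann. of Math.* 65 (1957).
- [J] P. Jolissaint, Almost and weakly almost periodic functions on the unitary groups of von Neumann algebras, arXiv:2006.08146.
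- [K] A. A. Kirillov, Representations of the infinite-dimensional unitary group, *Dokl. Akad. Nauk SSSR* 212 (1973).
- [N] K.-H. Neeb, Unitary representations of unitary groups, arXiv:1308.1500.
- [Ne] N. I. Nessonov, Schur–Weyl duality for the unitary groups of $\mathrm{II}_1$-factors, arXiv:1312.0824.
- [O] G. I. Olshanski, Unitary representations of the infinite-dimensional classical groups $U(p,\infty)$, $SO_0(p,\infty)$, $Sp(p,\infty)$ and the corresponding motion groups, *Funct. Anal. Appl.* 12 (1978).
- [Pa] A. L. T. Paterson, Harmonic analysis on unitary groups, *J. Funct. Anal.* 53 (1983).
- [Pe] V. Pestov, Amenability versus property (T) for non-locally compact topological groups, *Trans. Amer. Math. Soc.* 370 (2018); arXiv:1512.01572.
- [Pi] D. Pickrell, The separable representations of $U(H)$, *Proc. Amer. Math. Soc.* 102 (1988).
- [Po1] S. Popa, On a problem of R. V. Kadison on maximal abelian \*-subalgebras in factors, *Invent. Math.* 65 (1981).
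- [Po2] S. Popa, On a class of type $\mathrm{II}_1$ factors with Betti numbers invariants, *Ann. of Math.* 163 (2006).
- [S] S. Solecki, Unitary representations of the groups of measurable and continuous functions with values in the circle, arXiv:1409.5848.
- [T] M. Takesaki, *Theory of Operator Algebras I*, Springer, 1979.
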